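\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmmain}{Theorem}
\newtheorem*{cormain}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathfrak r}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}

\title[Ancient solutions near the centro-affine normal flows]
{GAUSS CURVATURE FLOWS NEAR THE CENTRO-AFFINE ONES:\\ ANCIENT SOLUTIONS AND ELLIPSOIDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension and for all $\alpha$ near $1/(n+2)$, the compact convex ancient solutions of the flow by the $\alpha$-th power of the Gauss curvature are in one-to-one correspondence with the shapes of ellipsoids, and that every compact convex solution is asymptotic to exactly one of them. For origin-symmetric solutions the same holds near each $p$ centro-affine normal flow.
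\end{abstract}

\maketitle

\section{Introduction}
We work in $\mathbb R^{n+1}$, $n\ge1$. By a \emph{convex body} we mean a compact convex set with interior points. Its volume is $V(K)$, its support function is $s=s_K:\Sn\to\mathbb R$, and $B$ is the unit ball. We call $K$ \emph{strictly convex} if $\partial K$ is smooth and has positive Gauss curvature $\mathcal K$. In that case $\rr=\nabla^2s+sI$ is positive definite and $\det\rr=1/\mathcal K$.

For bodies with the origin in their interiors, put
\[
d(K,L)=\max_{\Sn}\Big|\log\frac{s_K}{s_L}\Big|,\qquad
\mathcal I(K)=\int_Kx\otimes x\,dx,\qquad
Q(K)=\frac{\mathcal I(K)}{(\det\mathcal I(K))^{1/(n+1)}}.
\]
The distance $d$ is invariant under $GL(n+1)$. The matrix $Q(K)$ records the shape of the ellipsoid of inertia of $K$. It belongs to the space $\mathcal Q\cong SL(n+1)/SO(n+1)$ of positive definite matrices of determinant one, which has dimension $n(n+3)/2$. The \emph{eccentricity} of $K$ is $\max s/\min s$.

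For $\alpha>0$ and $b\ge1$ consider the flow
\begin{equation}\label{flow}
\partial_tX=-\langle X,\nu\rangle^{1-b}\,\mathcal K^{\alpha}\,\nu,
\qquad\text{equivalently}\qquad
\partial_ts=-s^{1-b}(\det\rr)^{-\alpha},
\end{equation}
where $\nu$ is the outer normal. For $b=1$ this is the flow by a power of the Gauss curvature. It is invariant under $SL(n+1)$ exactly when
\[
\vartheta:=n+2-\frac b\alpha
\]
vanishes. The flows with $\vartheta=0$ and $\alpha=p/(p+n+1)$, $1\le p<\infty$, are Stancu's $p$ centro-affine normal flows \cite{St}, or $p$-flows. The two families meet at the affine normal flow, $b=1$, $\alpha=1/(n+2)$.

A \emph{solution} is a maximal smooth family $\{K_t\}$ of strictly convex bodies satisfying \eqref{flow}. If $b>1$, we require the bodies to be origin-symmetric. If $b=1$, we assume no symmetry. The volume of a solution tends to zero in finite time (Lemma \ref{reg}). We make this time $t=0$, and if $b=1$ we translate so that the origin lies in every $K_t$. Thus a solution is defined on an interval $[-T,0)$, or on $(-\infty,0)$. In the latter case it is \emph{ancient}, and we write $T=\infty$.

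The compact ancient solutions of the affine normal flow are contracting ellipsoids, by Loftin and Tsui \cite{LT} for $n\ge2$ and by Chen \cite{Chen} for $n=1$. Ivaki \cite{Iv} proved the same for origin-symmetric solutions of the planar $p$-flows, and Chen \cite{Chen} remarked that his own argument applies to symmetric $p$-flows as well. Without affine invariance there are other ancient solutions. For $b=1$ and $n=1$, classifications were obtained in \cite{DHS} for $\alpha=1$, in \cite{B+} for $2/3<\alpha<1$, and in \cite{CS} for $\alpha<1/3$. For $n\ge2$, Choi, Choi and Daskalopoulos \cite{CCD} treated $\alpha=1$ for solutions lying in a cylinder of bounded cross-section. We know of no published classification for $b=1$, $n\ge2$ and $\alpha\ne1/(n+2)$ that is free of such an assumption. Forward in time, solutions with $b=1$ become ellipsoidal if $\alpha=1/(n+2)$ \cite{A96} and round if $\alpha>1/(n+2)$ \cite{AGN,BCD}. For the $p$-flows with $n\ge2$, Ivaki and Stancu \cite{IS} obtained sequential convergence modulo $SL(n+1)$ for a bounded range of $p$, and Ivaki \cite{Iv2} treated large $p$ under a pinching condition on the Mahler volume. Here we show that ellipsoids continue to parametrize the ancient solutions after affine invariance is lost.

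\begin{thmmain}
Let $n\ge1$, $\frac1{n+2}\le\alpha_0<1$ and $b_0=(n+2)\alpha_0$. There are $\varepsilon>0$ and $C<\infty$ such that the following statements hold whenever
\begin{equation}\label{near}
b\ge1,\qquad|\alpha-\alpha_0|+|b-b_0|<\varepsilon.
\end{equation}
\begin{enumerate}
\item For each $Q\in\mathcal Q$ there is exactly one ancient solution with $Q(K_{-1})=Q$. It is invariant under every orthogonal map that commutes with $Q$.
\item For each solution $\{L_t\}$ on $[-T,0)$ there is exactly one ancient solution $\{K_t\}$ with $d(K_t,L_t)=O(|t|^{1/2})$ as $t\to0$. It satisfies
\[
d(K_t,L_t)\le C\,(|t|/T)^{1/2}\qquad\text{for }-T/2\le t<0.
\]
\item If $\vartheta=0$, the ancient solutions are the contracting origin-centered ellipsoids. If $\vartheta\ne0$, the contracting ball is the only homothetic ancient solution. Every other one becomes round at one end of $(-\infty,0)$, and its eccentricity tends to infinity at the other end. The round end is $t\to0$ if $\vartheta>0$, and $t\to-\infty$ if $\vartheta<0$.
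\end{enumerate}
\end{thmmain}

With $\alpha_0=1/(n+2)$ and $b=1$, this classifies all compact strictly convex ancient solutions of the $\mathcal K^\alpha$ flow for an open interval of powers, with no assumption on symmetry, entropy, pinching or collapsing. Each of them turns out to be symmetric about $n+1$ orthogonal hyperplanes. For mean curvature flow, ancient ovals have recently been classified by finite-dimensional data in \cite{BL,CDZ}. With $\vartheta=0$, the theorem removes the pinching condition from \cite{Iv2} and gives full convergence.

\begin{cormain}
Let $1\le p<\infty$ and $\beta=\frac{p+n+1}{(2n+2)p}$. For every origin-symmetric solution of the $p$-flow, $|t|^{-\beta}L_t$ converges smoothly to an origin-centered ellipsoid as $t\to0$.
\end{cormain}

The number $\varepsilon$ comes from compactness and is not explicit, and we do not determine the full range of powers for which (1) holds. Some restriction is to be expected: for $b=\alpha=1$ and $n\ge2$, the weak ancient solutions in \cite{CCD} form an infinite-dimensional family.

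The main difficulty is that the solutions become arbitrarily eccentric. After a linear normalization, the equation carries a weight that may degenerate along a great sphere, so uniform Schauder estimates are not available. Proposition \ref{lin} linearizes the difference of two solutions without them. We borrow several ideas. The combination of a Harnack estimate, the volume product and Petty's lemma is from \cite{Iv}, and the affine compactness argument is from \cite{Chen}. The contact set argument is that of Krylov and Tso \cite{Kr,Tso2}, used in the manner of Savin \cite{Sa}. The blow-up of differences follows Simon \cite{Si}. A topological construction of families of ovals appears in \cite{DH}.

\section{Harnack estimate}
Write $F=-\partial_ts$ and $\gamma=n\alpha/(1+n\alpha)$. The flow obeys the comparison principle. It commutes with orthogonal maps and with the dilations $K_t\mapsto\lambda K_{t/\lambda^{b+n\alpha}}$. The next estimate is due to Chow \cite{Chow} and Andrews \cite{A94} for $b=1$ and to Ivaki \cite{Iv,Iv2} for $\vartheta=0$. We give the short proof for all $b\ge1$.

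\begin{proposition}\label{har}
If the flow starts at time $-T$, then $\partial_t\big((t+T)^\gamma F\big)\ge0$. For ancient solutions, $\partial_tF\ge0$.
\end{proposition}
\begin{proof}
Put $\mathcal Du=\tr\big(\rr^{-1}(\nabla^2u+uI)\big)$, $g=F/s$ and $\mathcal P=\partial_t\log F$. Since $\partial_t\rr=-(\nabla^2F+FI)$, we have
\[
\mathcal P=(b-1)g+\alpha\mathcal DF,\qquad
\partial_tg=g(\mathcal P+g),\qquad
\partial_t\mathcal DF\ge\mathcal D(F\mathcal P)+\tfrac1n(\mathcal DF)^2.
\]
At a spatial minimum of $\mathcal P$ we have $\mathcal D(F\mathcal P)\ge\mathcal P\,\mathcal DF$, and hence
\[
\partial_t\mathcal P\ge\mathcal P^2+(b-1)g^2+\frac{(\mathcal P-(b-1)g)^2}{n\alpha}.
\]
If $\mathcal P<0$, the right-hand side is at least $\mathcal P^2/\gamma$. Therefore $\mathcal P\ge-\gamma/(t+T)$.
\end{proof}

\begin{corollary}\label{sand}
Every solution satisfies
\begin{equation}\label{log}
0\le\frac{\partial\log s}{\partial\log|t|}\le2\qquad\text{on }[-T/2,0).
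\end{equation}
If $T<\infty$, then also $s(\cdot,t)\ge\big(1-(1-|t|/T)^{1-\gamma}\big)s(\cdot,-T)$ on $[-T,0)$.
\end{corollary}
\begin{proof}
For $-T/2\le t\le t'<0$ we have $F(t')\ge F(t)/2$. Since $s$ stays positive, $s(t)\ge|t|F(t)/2$. The second claim holds because $s$ is a positive concave function of $(t+T)^{1-\gamma}$.
\end{proof}

\begin{lemma}\label{reg}
If $s$ and $F$ lie between two positive constants on a time interval, then $\rr^{-1}$ and all derivatives of $s$ are bounded away from its initial time, in terms of these constants. The volume of every solution tends to zero in finite time.
\end{lemma}
\begin{proof}
By hypothesis, $\det\rr$ lies between positive constants. If $n\ge2$, consider a point where the largest eigenvalue $\rr_{11}$ is maximal. The concavity of $\log\det$ and the identity $\rr_{kk,11}=\rr_{11,kk}+\rr_{kk}-\rr_{11}$ give
\[
\partial_t\rr_{11}\le F\Big(\frac{b-1}s\,\rr_{11}+n\alpha-\alpha\,\rr_{11}\tr\rr^{-1}\Big)
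\le C+C\rr_{11}-C^{-1}\rr_{11}^{n/(n-1)}.
\]
So, for every $n$, $\rr$ is bounded above and below after any positive time. The equation is then uniformly parabolic and concave, and the first claim follows from \cite{Kr}.

The existence time is finite by comparison with balls. If the volume did not tend to zero, we could assume $s\ge2\rho>0$ throughout, by symmetry if $b>1$ and by a translation if $b=1$. Following Tso \cite{Tso1}, put $W=F/(s-\rho)$. At its spatial maximum, $\mathcal DF\le W(n-\rho\tr\rr^{-1})$, so
\[
\partial_tW\le CW^2-C^{-1}W^{2+1/(n\alpha)}.
\]
Thus $F$ is bounded above. It is bounded below by Proposition \ref{har}. By the first claim the solution extends, a contradiction.
\end{proof}

\section{Affine setting}
From now on $\alpha_0$ and $b_0$ are fixed, and $\varepsilon$ is so small that $\alpha<1$ and $|\vartheta|<1/2$. Put
\[
q=\frac1\alpha,\qquad a=q(b-1),\qquad\beta=\frac1{(2n+2)\alpha_0},
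\]
and let $q_0,a_0$ be the values of $q,a$ at $(\alpha_0,b_0)$. Then $q_0+a_0=n+2$.

An \emph{affine copy} of a solution is a family $A^{-1}K_{\lambda t}$ with $A\in GL(n+1)$ and $\lambda>0$. Proposition \ref{har} and Corollary \ref{sand} hold for affine copies. Since $s^{n+2}\det\rr$ is invariant under $SL(n+1)$, an affine copy satisfies
\begin{equation}\label{weight}
F^qs^a\det\rr=f,\qquad f(\nu)=c\,|M\nu|^{-\vartheta}.
\end{equation}
Here $M=A^{-\mathsf T}/\|A^{-\mathsf T}\|$, and $c>0$ depends only on $A$, $\lambda$ and the exponents.

A \emph{critical sequence} is a sequence $K^j$ of affine copies of solutions with $(\alpha_j,b_j)\to(\alpha_0,b_0)$ and $T_j\to\infty$, where $T_j=\infty$ is allowed. For each $j$ there is a unit vector $e_j$ with $|\langle\nu,e_j\rangle|\le|M_j\nu|\le1$. Hence $f_j/c_j\to1$ in $L^2(\Sn)$. Along a subsequence, the convergence is locally uniform off one great sphere.

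\begin{proposition}\label{comp}
Let $K^j$ be a critical sequence, and suppose that $K^j_{-1}$ converges to a convex body $E$. Then $E$ is an origin-centered ellipsoid. The support functions and speeds of $K^j_t$ converge locally uniformly on $\Sn\times(-\infty,0)$ to those of $|t|^\beta E$, and
\begin{equation}\label{const}
c_j\to\beta^{q_0}\big(V(E)/V(B)\big)^2.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: a limit exists.} On compact time intervals, \eqref{log} bounds $s_j$ and $F_j$ above and the inradius below. Proposition \ref{har} gives $\partial_tF_j\ge-o(1)$. So a subsequence converges to a family of convex bodies $K_t$ whose support function is concave in $t$. Moreover, $F_j\to F:=-\partial_ts$ wherever this derivative exists. Integrating \eqref{weight} at $t=-1$ shows that $c_j$ is bounded.

For measurable $U\subset\Sn$, H\"older's inequality gives
\begin{equation}\label{hold}
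\int_UF_j\det\rr_j\,d\nu\le\big(\max s_j^{1-b_j}\big)\Big(\int_Uf_j\,d\nu\Big)^{\alpha_j}\Big(\int_{\Sn}\det\rr_j\,d\nu\Big)^{1-\alpha_j}.
\end{equation}
The first factor equals one if $b_j=1$. If $b_j>1$, symmetry bounds it in terms of the diameter and a lower bound for the volume. For $U=\Sn$, the left-hand side is $-\frac d{dt}V(K^j_t)$. Hence $|\frac d{dt}V(K^j_t)|\le C(v)c_j^{\alpha_j}$ as long as $t\ge-1$ and $V(K^j_t)\ge v>0$. Since $V(K^j_t)\to0$ as $t\to0$, we may assume $c_j\to c>0$, and we also get $V(K_t)\to0$ as $t\to0$.

Let $S_t$ be the surface area measure of $K_t$. For almost every $t$,
\begin{equation}\label{weak}
dS_t\ge c\,F^{-q_0}s^{-a_0}\,d\nu,\qquad
-\frac d{dt}V(K_t)=c\int F^{1-q_0}s^{-a_0}\,d\nu.
\end{equation}
The inequality follows from Fatou's lemma. The identity follows from Vitali's theorem, because \eqref{hold} gives uniform integrability.

\emph{Step 2: the volume product is monotone.} Let $z(t)$ be the Santal\'o point of $K_t$; it is the origin if $b_0>1$. Put
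\[
\sigma=s-\langle z(t),\nu\rangle,\qquad g=F/\sigma,\qquad d\mu=\sigma^{-n-1}d\nu,\qquad V^*=\frac1{n+1}\int d\mu.
\]
The functions $V$ and $V^*$ are locally Lipschitz in $t$. The point $z(t)$ minimizes $V^*$ among all centers, so $\frac d{dt}V^*=\int g\,d\mu$ almost everywhere. By \eqref{weak},
\[
(n+1)V=\int\sigma\,dS_t\ge c\int g^{-q_0}d\mu,\qquad-\frac d{dt}V=c\int g^{1-q_0}d\mu.
\]
Chebyshev's integral inequality now gives Stancu's monotonicity \cite{St} for the limit:
\begin{equation}\label{mono}
\frac1{n+1}\frac d{dt}\log(VV^*)\ge\frac{\int g\,d\mu}{\int d\mu}-\frac{\int g^{1-q_0}d\mu}{\int g^{-q_0}d\mu}\ge0.
\end{equation}
If the left-hand side vanishes, then $g$ is constant almost everywhere and the inequality in \eqref{weak} is an equality. Then $dS_t$ is a multiple of $\sigma^{-n-2}d\nu$. A convex body with this property is an ellipsoid centered at $z(t)$, by Petty \cite[Lemma 8.1]{Pe} and Caffarelli's regularity theory; see \cite[Section 10.5]{Sch}.

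\emph{Step 3: all limits are ellipsoids.} Let $\mathcal A$ be the set of all limits obtained in Step 1, over all critical sequences and all $E$. It is invariant under linear maps and under $t\mapsto\lambda t$. By John's lemma and a diagonal argument, some member of $\mathcal A$ minimizes the value of $VV^*$ at $t=-1$. By \eqref{mono} and minimality, its volume product is constant for $t\le-1$. So the minimum is the volume product of an ellipsoid. By the Blaschke--Santal\'o inequality, this is the largest possible value. Hence $VV^*$ is constant along every member of $\mathcal A$.

Thus, for almost every $t$, $K_t$ is an ellipsoid centered at $z(t)$ and $F=g(t)\sigma$ is even in $\nu$. It follows that $z$ is constant and that $K_t-z$ contracts homothetically. Since $V(K_t)\to0$ and $0\in K_t$, we have $z=0$. Equality in \eqref{weak} then gives $K_t=|t|^\beta E$ and \eqref{const}. The limit is thus independent of the subsequence. It is $C^1$ in time and $\partial_tF_j\ge-o(1)$, so the speeds converge locally uniformly.
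\end{proof}

\begin{corollary}\label{close}
For every $\eta>0$ there are $\varepsilon>0$ and $\Lambda>2$ with the following property. Assume \eqref{near}, let $K$ be a solution on $[-T,0)$, and let $|t|\le T/\Lambda$. Then:
\begin{enumerate}
\item[(i)] $d(K_t,E)\le\eta$ for some origin-centered ellipsoid $E$;
\item[(ii)] $\big|\,|t|F/s-\beta\,\big|\le\eta$ at time $t$;
\item[(iii)] if $L$ is a solution on $[-T,0)$ with $Q(L_t)=Q(K_t)$, then $d(K_t,L_t)\le\eta$.
\end{enumerate}
\end{corollary}
\begin{proof}
The statements are invariant under passing to affine copies. If one failed, we would obtain a critical sequence violating it at $t=-1$. By John's lemma and Proposition \ref{comp}, we may assume $K^j_{-1}\to B$. Then (i) and (ii) hold for large $j$.

In (iii), $Q(L^j_{-1})\to I$. For a convex body $L$ containing the origin, $\langle\mathcal I(L)e,e\rangle/V(L)$ is comparable to the squared width in the direction $e$. So, along a subsequence, suitable multiples $\rho_j^{-1}L^j_{-1}$ converge to a body of volume $V(B)$. By Proposition \ref{comp}, this body is $B$. The constant in \eqref{weight} for $\rho_j^{-1}L^j$ is $\rho_j^{-n-q_jb_j}c_j$. By \eqref{const}, $\rho_j\to1$, and (iii) holds for large $j$.
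\end{proof}

We take $\varepsilon$ so small that Corollary \ref{close} applies with some $\eta\le\min\{1,\beta/2\}$. By (ii), every solution then contracts to the origin.

\begin{corollary}\label{smooth}
Fix $(\alpha,b)$ satisfying \eqref{near}. Consider a sequence of solutions with $T\to\infty$ whose eccentricities at some fixed time are bounded. Then a subsequence converges smoothly to an ancient solution.
\end{corollary}
\begin{proof}
Comparison with contracting balls bounds $s$ above and below at the given time. By Corollary \ref{close}(ii), $s$ and $F$ lie between positive constants on compact time intervals, and $s\le C|t|^{\beta/2}$ near $t=0$. Apply Lemma \ref{reg}.
\end{proof}

\section{The difference of two solutions}
Put $R(t)=|t|^\beta$.

\begin{proposition}\label{lin}
Let $K^j$ and $L^j$ be critical sequences with the same exponents and the same weights $f_j$, both converging to $R(t)B$. Suppose that $0<\delta_j\to0$ and that
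\[
v_j=(s_{L^j}-s_{K^j})/\delta_j
\]
is uniformly bounded on compact time intervals. Then a subsequence of $v_j$ converges locally uniformly to $R\omega$, where
\begin{equation}\label{heat}
(2n+2)\,|t|\,\partial_t\omega=\Delta\omega+(2n+2)\,\omega\qquad\text{on }\Sn\times(-\infty,0).
\end{equation}
\end{proposition}
\begin{proof}
We drop the index $j$ from the bodies, exponents and coefficients. All estimates are on compact time intervals. Put $F_\infty=-R'$ and $c=\lim c_j$.

\emph{Step 1: the equation for $v_j$.} For $0\le\tau\le1$, let $s_\tau,F_\tau,\rr_\tau$ be the quantities belonging to $(1-\tau)K_t+\tau L_t$. Subtracting the two equations $\det\rr=fF^{-q}s^{-a}$ gives
\begin{equation}\label{diff}
\operatorname{div}(\mathcal U\nabla v_j)+(\tr\mathcal U)v_j=f\,(\mathfrak m\,\partial_tv_j-\mathfrak n\,v_j),
\end{equation}
where
\[
\mathcal U=\int_0^1\operatorname{cof}\rr_\tau\,d\tau,\qquad
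\mathfrak m=q\,s_L^{-a}\int_0^1F_\tau^{-q-1}d\tau,\qquad
\mathfrak n=a\,F_K^{-q}\int_0^1s_\tau^{-a-1}d\tau.
\]
The tensor $\mathcal U$ is divergence free. By Proposition \ref{comp}, $\mathfrak m$ and $\mathfrak n$ converge uniformly to functions of $t$ satisfying
\begin{equation}\label{coef}
c\,\mathfrak m_\infty=q_0R^n/F_\infty,\qquad c\,\mathfrak n_\infty=a_0R^{n-1}.
\end{equation}
The Harnack estimate gives $\partial_t\mathfrak m\le C$. Together with the uniform convergence of $\mathfrak m$, this yields, for each subinterval $J$ and uniformly in $\nu$,
\begin{equation}\label{bv}
\int_J|\partial_t\mathfrak m|\,dt\le C|J|+o(1).
\end{equation}

Next we claim that
\begin{equation}\label{U}
\mathcal U\to R^{n-1}I\quad\text{in }L^1.
\end{equation}
For each of the two solutions, $\det\rr\to R^n$ in $L^1$, and $\int\tr\rr\,d\nu=n\int s\,d\nu\to nR|\Sn|$. Hence the non-negative function $\tr\rr-n(\det\rr)^{1/n}$ tends to zero in $L^1$, and $\rr\to RI$ in measure. So $\mathcal U\to R^{n-1}I$ in measure. The integral of $\tr\mathcal U$ converges to that of $nR^{n-1}$, by continuity of intrinsic volumes. Since $\mathcal U\ge0$, \eqref{U} follows.

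\emph{Step 2: convergence in measure.} Multiply \eqref{diff} by $v_j$ and integrate by parts in space and time. By \eqref{bv} and \eqref{U},
\[
\iint\mathcal U(\nabla v_j,\nabla v_j)\,d\nu\,dt\le C.
\]
Since $\mathcal U\ge\frac1n\operatorname{cof}\rr_K$, we have
\[
|\nabla v_j|^2\le n\,\mathcal U(\nabla v_j,\nabla v_j)\,\frac{\tr\rr_K}{\det\rr_K}.
\]
On compact sets that avoid the exceptional great sphere, $\det\rr_K$ is bounded below. By the Cauchy--Schwarz inequality, $\nabla v_j$ is bounded in $L^1$ on such sets.

For $\psi\in C^\infty(\Sn)$, equation \eqref{diff} gives
\begin{equation}\label{test}
\frac d{dt}\int f\mathfrak m\,v_j\psi\,d\nu
=\int v_j\Big(\tr\big(\mathcal U(\nabla^2\psi+\psi I)\big)+f(\mathfrak n+\partial_t\mathfrak m)\psi\Big)d\nu.
\end{equation}
So the integrals on the left have uniformly bounded variation in $t$. By Helly's theorem, and since $f\mathfrak m\to c\,\mathfrak m_\infty>0$ in $L^1(\Sn)$, a subsequence of $v_j(\cdot,t)$ converges weakly for every $t$. Mollifying in $\nu$ and using the gradient bound, we conclude that $v_j$ converges in measure to a locally bounded function $v$.

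By \eqref{bv}, we may assume that the measures $f\,v_j\,\partial_t\mathfrak m\,d\nu\,dt$ converge weakly to a measure with a locally bounded density $h$. By \eqref{U} and \eqref{test},
\begin{equation}\label{limit}
\partial_t(c\,\mathfrak m_\infty v)=R^{n-1}(\Delta v+nv)+c\,\mathfrak n_\infty v+h
\end{equation}
in the sense of distributions. By linear parabolic theory, $v$ has a continuous representative, which we use from now on.

\emph{Step 3: uniform convergence.} Suppose that, along a subsequence,
\[
v_j(\nu_j,t_j)\ge v(\nu_0,t_0)+4\eta,\qquad(\nu_j,t_j)\to(\nu_0,t_0),\qquad\eta>0.
\]
Put
\[
\psi(\nu,t)=\psi_0(t)-N\langle\nu,\nu_0\rangle,\qquad
\psi_0(t)=v(\nu_0,t_0)+2\eta+N+N(t_0-t).
\]
Since $v$ is continuous, we can fix $N$ so large that, for large $j$,
\[
\psi\ge v+\eta\ \text{ on }\Sn\times[2t_0,t_j],\qquad\psi\ge v_j+\eta\ \text{ at }t=2t_0.
\]
We realize $\psi$ by translating $K$ and changing its time variable:
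\[
P_t=K_{\zeta(t)}-\delta_jN\nu_0,\qquad\zeta(t)=t-\delta_j\psi_0(t)/F_\infty(t).
\]
Because $F_K\to F_\infty$ uniformly,
\[
u:=s_P-s_L=\delta_j\big(\psi-v_j+o(1)\big).
\]
The two solutions have the same weight, $\zeta'=1+O(\delta_j)$, and $s_K(\cdot,\zeta(t))=s_L(\cdot,t)+O(\delta_j)$. Hence
\begin{equation}\label{defect}
F_P^q\det\rr_P\le(1+C\delta_j)\,F_L^q\det\rr_L.
\end{equation}

Let $|z|<\eta\delta_j/2$. The function $u-\langle z,\nu\rangle$ is positive at $t=2t_0$ and negative at $(\nu_j,t_j)$. At a point where it first vanishes, we have $\nabla u+u\nu=z$, and this point belongs to
\[
\Gamma=\big\{(\nu,t)\in\Sn\times[2t_0,t_j]:\ \nabla^2u+uI\ge0,\ \ \partial_tu\le0,\ \ u\le\eta\delta_j/2\big\}.
\]
The map $(\nu,t)\mapsto\nabla u+u\nu$ has Jacobian $|\partial_tu|\det(\nabla^2u+uI)$ on $\Gamma$. There we have $F_P=F_L+|\partial_tu|$ and $\rr_P=\rr_L+\nabla^2u+uI$, so \eqref{defect} forces
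\[
|\partial_tu|\le C\delta_jF_L,\qquad0\le\nabla^2u+uI\le C\delta_j\,\rr_L.
\]
The area formula therefore gives
\[
V(B)\Big(\frac{\eta\delta_j}2\Big)^{n+1}\le C\delta_j^{n+1}\iint_\Gamma F_L\det\rr_L\le C\delta_j^{n+1}\iint_\Gamma f.
\]
But $v_j\ge v+\eta/4$ on $\Gamma$ for large $j$. Thus $|\Gamma|\to0$ by Step 2. Since $f$ is bounded in $L^2$, this is a contradiction. Exchanging $K$ and $L$ gives the opposite inequality. Hence $v_j\to v$ locally uniformly.

\emph{Step 4: the limit equation.} The measures $f\,\partial_t\mathfrak m\,d\nu\,dt$ are locally bounded and converge weakly to $c\,\mathfrak m_\infty'\,d\nu\,dt$. By Step 3, $h=c\,\mathfrak m_\infty'v$. Now \eqref{coef} and \eqref{limit} give
\[
\partial_tv=\frac{F_\infty}{q_0R}\big(\Delta v+(n+a_0)v\big).
\]
Substituting $v=R\omega$ and $F_\infty/R=\beta/|t|$ yields \eqref{heat}.
\end{proof}

\begin{lemma}\label{liou}
A solution of \eqref{heat} with $|\omega|\le C\max\{|t|^{1/2},|t|^{-1/2}\}$ is a time-independent spherical harmonic of degree two.
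\end{lemma}
\begin{proof}
The component of $\omega$ of degree $\ell$ is proportional to $|t|^{\mu_\ell}$, where
\[
\mu_\ell=\frac{\ell(\ell+n-1)}{2n+2}-1.
\]
We have $\mu_0<\mu_1=-\frac{n+2}{2n+2}<-\frac12$ and $\mu_2=0$. For $\ell\ge3$ we have $\mu_\ell\ge\frac{n+4}{2n+2}>\frac12$.
\end{proof}

\begin{proposition}\label{key}
There are $\varepsilon>0$, $\Lambda>2$ and $C$ with the following property. Assume \eqref{near}, let $K$ and $L$ be solutions on $[-T,0)$, and put $d(t)=d(K_t,L_t)$. Suppose that either
\begin{enumerate}
\item[(a)] $Q(K_{t_0})=Q(L_{t_0})$ for some $t_0\in[-T/\Lambda,0)$, or
\item[(b)] $d(t)=O(|t|^{1/2})$ as $t\to0$, in which case we put $t_0=0$.
\end{enumerate}
If $T=\infty$, then $K=L$. If $T<\infty$, then $d(t)\le C(|t|/T)^{1/2}$ on $[-T/2,t_0)$.
\end{proposition}
\begin{proof}
Put $\varpi(t)=\max\{|t|^{1/2},|t_0||t|^{-1/2}\}$ and $S=\sup_{[-T/2,0)}d/\varpi$. By \eqref{log}, $d$ is a $2$-Lipschitz function of $\log|t|$, so $S<\infty$. We may assume $S>0$. Choose $t_*$ with $d(t_*)\ge\frac23S\varpi(t_*)$.

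First we bound $d(t_*)$. If $|t_0|/4\le|t_*|\le4|t_0|$, then Corollary \ref{close}(iii) gives $d(t_*)\le1+2\log4$. Otherwise, move $t_*$ towards $t_0$ by a factor of four. This halves $\varpi$, so at the new time $d\le\frac34d(t_*)$. In either case,
\[
d(t_*)\le8\log4.
\]
It now suffices to prove that $|t_*|\ge T/\Lambda$ when $\varepsilon$ is small and $\Lambda$ is large. For $T=\infty$ this is absurd, and for $T<\infty$ it gives $S\le CT^{-1/2}$.

Suppose this fails along a sequence with $\varepsilon\to0$ and $\Lambda\to\infty$. Applying the same linear map and time scaling to both solutions, we obtain critical sequences with $t_*=-1$ and $K^j_{-1}\to B$. Put $\delta_j=d_j(-1)>0$. Along a subsequence, the rescaled times $t_0^j$ converge to some $t_0\in[-\infty,0]$. Locally uniformly in $t$,
\begin{equation}\label{growth}
\limsup_j\frac{d_j(t)}{\delta_j}\le\frac32
\begin{cases}
|t|^{-1/2},&t_0=-\infty,\\
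\max\{|t|^{1/2},|t|^{-1/2}\},&-\infty<t_0<0,\\
|t|^{1/2},&t_0=0.
\end{cases}
\end{equation}

Since $\delta_j$ is bounded, Proposition \ref{comp} lets us assume $L^j_t\to R(t)E$ for an origin-centered ellipsoid $E$. By \eqref{const}, $V(E)=V(B)$. Also $d_j(t)\to d(B,E)$ for every $t$. If $t_0$ is $-\infty$ or $0$, then \eqref{growth} gives $E=B$. In the remaining case $Q(E)=I$, and again $E=B$. So $\delta_j\to0$.

Proposition \ref{lin} now yields a solution $\omega$ of \eqref{heat} with
\[
\max|\omega(\cdot,t)|=\lim_j d_j(t)/\delta_j,\qquad\max|\omega(\cdot,-1)|=1.
\]
By Lemma \ref{liou}, $\omega$ is a time-independent harmonic of degree two. This contradicts \eqref{growth} if $t_0$ is $-\infty$ or $0$.

In the remaining case, let $x_\tau=\nabla s_\tau+s_\tau\nu$. These maps converge uniformly to $R\nu$. At time $t_0^j$ we have
\[
\frac{\mathcal I(L^j)-\mathcal I(K^j)}{\delta_j}
=\int_0^1\!\!\int v_j\,x_\tau\otimes x_\tau\det\rr_\tau\,d\nu\,d\tau
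\longrightarrow R(t_0)^{n+3}\int\omega\,\nu\otimes\nu\,d\nu.
\]
By (a), the left-hand side is a multiple of $\mathcal I(K^j)$, so the limit is a multiple of $I$. For a harmonic of degree two, this forces $\omega=0$, a contradiction.
\end{proof}

\section{Proof of the main Theorem}
\begin{proof}[Proof of (1)]
Uniqueness follows from Proposition \ref{key}(a). The symmetry statement follows from uniqueness.

For existence, let $Q\in\mathcal Q$ and $T\ge1$. Among the origin-centered ellipsoids $E$ with $Q(E)=Q$, exactly one has lifetime $T$. Start the flow from it at time $-T$, and put $\Phi_T(Q)=Q(K_{-1})$. By comparison with dilated solutions, $\Phi_T(Q)$ is continuous in $(T,Q)$. Also $\Phi_1$ is the identity.

By Corollary \ref{sand}, $\kappa E\subset K_{-1}\subset E$, where $\kappa>0$ depends only on $\gamma$ and an upper bound for $T$. So, for bounded $T$, the maps $\Phi_T$ move points a bounded distance in the invariant metric of $\mathcal Q$. They therefore form a proper homotopy. Since $\mathcal Q$ is homeomorphic to a Euclidean space, each $\Phi_T$ has degree one and is onto.

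Thus, for each $Q$ and each $T\geq1$, there is a solution on $[-T,0)$ with $Q(K_{-1})=Q$. Let $T\to\infty$. By Corollary \ref{close}(i), the eccentricities at $t=-1$ are bounded. Corollary \ref{smooth} gives the required ancient solution.
\end{proof}

\begin{proof}[Proof of (2)]
Let $t_i\to0$. By (1) and a dilation, there are ancient solutions $K^i$ with $Q(K^i_{t_i})=Q(L_{t_i})$. For large $i$, Proposition \ref{key}(a) gives
\[
d(K^i_t,L_t)\le C(|t|/T)^{1/2}\qquad\text{on }[-T/2,t_i).
\]
By Corollary \ref{smooth}, a subsequence converges to an ancient solution that satisfies this estimate on $[-T/2,0)$. Uniqueness follows from Proposition \ref{key}(b).
\end{proof}

\begin{proof}[Proof of (3)]
If $\vartheta=0$, the contracting origin-centered ellipsoids realize every $Q$. By (1), there are no other ancient solutions.

Let $\vartheta\ne0$, and put $m=qb-1=n+1-\vartheta$. For $\det A=1$, the substitution $\nu=A^{-\mathsf T}\xi/|A^{-\mathsf T}\xi|$ gives
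\begin{equation}\label{subs}
s_{AB}^{-m}\,d\nu=|A^{-\mathsf T}\xi|^{-\vartheta}\,d\xi.
\end{equation}

Consider first a homothetic solution. Then $\det\rr$ is a multiple of $s^{-m-1}$. The divergence theorem gives $\int(\nabla s+s\nu)\otimes\nu\,\det\rr\,d\nu=V(K)\,I$. An integration by parts on $\Sn$ gives
\[
\int(\nabla s+s\nu)\otimes\nu\;s^{-m-1}d\nu=\frac1m\int s^{-m}\big(I-\vartheta\,\nu\otimes\nu\big)\,d\nu.
\]
Since $\vartheta\ne0$, it follows that
\begin{equation}\label{iso}
\int s^{-m}\big((n+1)\,\nu\otimes\nu-I\big)\,d\nu=0.
\end{equation}

Suppose there were non-round homothetic solutions $L^j$ with $(\alpha_j,b_j)\to(\alpha_0,b_0)$ and $\vartheta_j\ne0$. By Corollary \ref{close}(i), the distance from $L^j_{-1}$ to a multiple of some $A_jB$ tends to zero. Let $M$ be a subsequential limit of $A_j^{-\mathsf T}/\|A_j^{-\mathsf T}\|$. By \eqref{subs} and \eqref{iso}, the matrix
\[
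\int\frac{M\xi\otimes M\xi}{|M\xi|^2}\,d\xi
\]
is a multiple of $I$. In a singular value basis, a strictly larger singular value of $M$ gives a strictly larger diagonal entry, as one sees by exchanging two coordinates. So $M$ is orthogonal, and the eccentricity of $L^j_{-1}$ tends to one.

Let $K^j$ be the contracting ball. By comparison, its radius lies between $\min s_{L^j}$ and $\max s_{L^j}$. So, after multiplication by a common factor, both solutions converge to $R(t)B$. The distance $\delta_j=d(K^j_t,L^j_t)>0$ is independent of $t$. Proposition \ref{lin} and Lemma \ref{liou} give a non-zero harmonic $\omega$ of degree two. Subtracting the identities \eqref{iso} for $L^j$ and $K^j$ and dividing by $\delta_j$ gives
\[
\int\omega\,\big((n+1)\,\nu\otimes\nu-I\big)\,d\nu=0,
\]
a contradiction. Thus, for small $\varepsilon$, the ball is the only homothetic solution.

Now take any ancient solution, and consider the scale-invariant entropy (cf.\ \cite{A97,AGN})
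\[
\mathcal E(t)=\frac1m\log\int s^{-m}d\nu+\frac1{n+1}\log V(K_t).
\]
With $g=F/s$ and $d\mu=s^{-m}d\nu$, we have
\[
\mathcal E'=\frac{\int g\,d\mu}{\int d\mu}-\frac{\int g^{1-q}d\mu}{\int g^{-q}d\mu}\ge0,
\]
and $\mathcal E$ is constant only on homothetic solutions. By Corollary \ref{close}(i), $K_t$ is within distance one of a multiple of $A_tB$, where $\det A_t=1$. Hence \eqref{subs} gives
\begin{equation}\label{proper}
\mathcal E(t)=-\frac\vartheta m\log\|A_t^{-1}\|+O(1).
\end{equation}

If $\mathcal E$ is unbounded at an end of $(-\infty,0)$, then the eccentricity tends to infinity there. Otherwise $\mathcal E$ has a finite limit at that end, and the eccentricity stays bounded. In this case, by Corollary \ref{smooth}, every sequence of dilations towards that end subconverges smoothly to an ancient solution of constant entropy, that is, to the ball. So the solution becomes round at that end, and $\mathcal E$ tends to the entropy of $B$.

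By \eqref{proper} and monotonicity, the limit of $\mathcal E$ is finite at $t=0$ if $\vartheta>0$, and at $t=-\infty$ if $\vartheta<0$. If it is finite at both ends, then $\mathcal E$ is constant and the solution is the contracting ball.
\end{proof}

\begin{proof}[Proof of the Corollary]
Apply the theorem with $\alpha=\alpha_0=p/(p+n+1)$ and $b=b_0$. By (2) and (3), there is an origin-centered ellipsoid $E$ with $d(|t|^{-\beta}L_t,E)=O(|t|^{1/2})$. Corollary \ref{smooth}, applied to the dilations of $L$, shows that the convergence is smooth.
\end{proof}

\end{document}
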